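\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}

\title{\bf Total Curvature of Regularization Paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract} \noindent
Adding a strictly convex function to the cost of a linear program creates a path that leads to an optimal solution. We prove that every such function, barrier or not, has paths whose total curvature is exponential in the number of variables. Following these paths takes exponentially many steps. For the entropy this happens already in optimal transport. Among the Tsallis entropies, Shannon's is the exact threshold: the worst-case curvature for transportation problems is polynomial for $q<1$, which includes the logarithmic barrier, and it is exponential for $q\geq 1$.
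\end{abstract}

\section{Introduction}
\label{sec1}

We study linear programs of the form
\begin{equation}
\label{eq:LP}
{\rm Minimize}\,\,\, c\cdot x \,\,\,\hbox{ over }\,\,\, P_{A,b}\,=\,\{x\in\RR^n_{\geq 0}: Ax=b\}.
\end{equation}
The $d\times n$ matrix $A$ has rank $d$. We always assume that $P_{A,b}$ is bounded and contains a positive vector. A {\em regularizer} is a lower semicontinuous convex function $\Phi:\RR^n_{\geq0}\to\RR\cup\{\infty\}$ which is finite on $\RR^n_{>0}$ and strictly convex wherever it is finite. It need not be smooth or separable. For each $\epsilon>0$, there is a unique solution $x^*(\epsilon)$ to the problem
\begin{equation}
\label{eq:reg}
{\rm Minimize}\,\,\, c\cdot x+\epsilon\,\Phi(x) \,\,\,\hbox{ over }\,\,\, P_{A,b}.
\end{equation}
Let $x^*(\infty)$ be the minimizer of $\Phi$ on $P_{A,b}$. We call the curve $\{x^*(\epsilon):0<\epsilon\leq\infty\}$ the {\em $\Phi$-path} of (\ref{eq:LP}). If $\Phi(x)=\sum_i H(x_i)$ then we speak of the {\em $H$-path}. The choice $H(t)=-\log t$ gives the {\em central path} of interior point methods, and $H(t)=t\log t-t$ gives the {\em entropic path}. Under standard smoothness hypotheses, $\Phi$-paths are also trajectories of mirror descent in continuous time \cite{ABB}.

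Sturmfels, Telen, Vialard and von Renesse \cite{STVR} compared the central path and the entropic path as algebraic curves, and they described how to solve (\ref{eq:LP}) by tracking the latter. Their measure of complexity is the degree, which counts complex points. A tracking algorithm sees only the real arc, so one wants to know how much that arc can wind. For the central path, the continuous Hirsch conjecture \cite{DTZ} predicted total curvature $O(n)$. Allamigeon, Benchimol, Gaubert and Joswig \cite{ABGJ} refuted this with examples of curvature $\Omega(2^{n/3})$. Allamigeon, Gaubert and Vandame \cite{AGV} then showed that following the path of any self-concordant barrier can take $\Omega(2^{n/2})$ steps. Their proof shows that such barriers behave like the logarithm. It does not apply to the entropy, or to power functions. This leaves the question whether the entropy, or some other regularizer, always has short paths. We show that none does.

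We use two measures for the complexity of a path. Following Milnor \cite{Mil}, its {\em total curvature} is the supremum, over all inscribed polygonal lines, of the sum of the turning angles. For a smooth curve this is the length of the curve of unit tangent vectors. The second measure is insensitive to scaling the coordinates. A path has {\em $m$ zigzags of amplitude $R\geq 1$} if there are indices $i,j$, a number $\rho>0$, and $m+1$ successive points on the path at which the inequalities
\begin{equation}
\label{eq:zigzag}
x_i> R\,\rho\, x_j \qquad {\rm and} \qquad \rho\, x_j> R\,x_i
\end{equation}
hold alternately. Zigzags give lower bounds for path-following methods (Proposition~\ref{prop:steps}).

\begin{example}[Tsallis entropies] \label{ex:tsallis}
The two regularizers in \cite{STVR} belong to the family with $H_q''(t)=t^{q-2}$, where $q \in \RR$. Explicitly,
$$ H_0(t)=-\log t,\qquad H_1(t)=t\log t-t,\qquad H_q(t)=\frac{t^q}{q(q-1)}\quad\hbox{for } q\neq 0,1. $$
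The case $q=2$ is quadratic regularization. See \cite{MNPN} for the use of this family in optimal transport. Let $\tau_q(m)$ be the supremum of the total curvature of the $H_q$-path over all transportation problems with at most $m$ rows and $m$ columns. Theorems \ref{thm:OT} and \ref{thm:TU} give
\begin{equation}
\label{eq:threshold}
\tau_q(m)=O_q(m^8\log m)\,\,\hbox{ for } q<1, \qquad
\tau_q(m)=\Omega\bigl(2^{m/4}/\sqrt m\,\bigr)\,\,\hbox{ for } q\geq 1.
\end{equation}
Optimal transport is the main application of the entropy. Yet, on these problems, the worst entropic path is exponentially more curved than the worst central path.
\hfill $\diamond$ \end{example}

Section \ref{sec2} constructs a family of deformed cubes. In Section \ref{sec3} we use it to prove our main result, Theorem \ref{thm:main}: {\em every regularizer on $\RR^n_{\geq 0}$ has a path with total curvature $\Omega(2^{n/2})$ and with $\Omega(2^{n/2})$ zigzags of any prescribed amplitude.} An arbitrary convex function need not have a tropical limit, so the method of \cite{ABGJ,AGV} is not available. We replace it by an argument from Ramsey theory. This finds one coordinate that $\Phi$ must keep large at exponentially many prescribed scales.

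Section \ref{sec4} treats optimal transport. There we also show that, for each $q\neq0$, exponential $H_q$-paths occur in linear programs whose entries have $O(n)$ bits (Theorem~\ref{thm:bits}). Hence following the entropic path does not even take weakly polynomial time, in contrast to following the central path \cite{Ren}. In both sections the path is steered along a planar shadow with many vertices. G\"artner, Jaggi and Maria \cite{GJM} used this idea for support vector machines. Black \cite{Bla} used it to defeat the steepest edge pivot rule for every norm. Weed's lower bounds for the entropy \cite{Weed} concern a different question, namely how small $\epsilon$ must be.

In Section \ref{sec5} we prove the upper bound in (\ref{eq:threshold}), for all totally unimodular matrices. This appears to be new even for the central path. The bounds on total curvature in \cite{DSV} are exponential for transportation problems. The polynomial bounds in \cite{VY} and \cite{MT} concern iteration counts and the Sonnevend curvature, which is a different integral.

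\begin{remark}
In Theorem \ref{thm:main} the regularizer is fixed before the linear program. Some hypothesis of this kind is needed, since the path is a point if $\Phi$ is the squared distance to an optimal solution. The barriers in \cite{AGV} must be self-concordant but may depend on the polytope, so neither result contains the other. Our lower bounds apply to methods that stay near the path. They say nothing about solving (\ref{eq:reg}) for a single value of $\epsilon$.
\end{remark}

\section{Cubes and their Shadows}
\label{sec2}

We begin with two general facts. The first lets us find points on a path without knowing~$\epsilon$.

\begin{lemma} \label{lem:level}
For $\mu$ larger than the optimal value of (\ref{eq:LP}), let $x[\mu]$ be the minimizer of $\Phi$ on $\{x\in P_{A,b}:c\cdot x\leq\mu\}$. The points $x[\mu]$ lie on the $\Phi$-path, in the order given by $\mu$.
\end{lemma}

\begin{proof}
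Some positive point of $P_{A,b}$ has $c\cdot x<\mu$. By Slater's condition, $x[\mu]$ minimizes $\Phi(x)+\lambda\, c\cdot x$ on $P_{A,b}$ for some $\lambda\geq0$. Thus $x[\mu]=x^*(1/\lambda)$. If $\mu<\mu'$ and $x[\mu]\neq x[\mu']$ then $c\cdot x[\mu]\leq\mu<c\cdot x[\mu']$. This gives the order, because $c\cdot x^*(\epsilon)$ is nondecreasing in $\epsilon$.
\end{proof}

\begin{proposition} \label{prop:steps}
Suppose the $\Phi$-path has $m$ zigzags of amplitude $R$. Let $(\epsilon,\tilde x)$ move continuously, with $\epsilon$ running through the entire range of these zigzags, subject to
$$ R^{-1/2}\,x^*(\epsilon)\,\leq\,\tilde x\,\leq\, R^{1/2}\,x^*(\epsilon). $$
If each step of $\tilde x$ is a straight segment, either in the coordinates $x$ or in the coordinates $\log x$, then there are at least $m$ steps.
\end{proposition}

\begin{proof}
By (\ref{eq:zigzag}), the sign of $\tilde x_i-\rho\tilde x_j$ alternates $m$ times. It is monotone during each step.
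\end{proof}

Segments in $\log x$ are the natural steps on a toric variety. For the entropy, they come from linear steps in $1/\epsilon$ and in the logarithms of the scaling factors.

Fix integers $r,T\geq2$, and set $N=2r+1$ and $m_i=2^i-1$. We write $w=(y,u_1,v_1,\ldots,u_r,v_r)$ for the coordinates on $\RR^N$. Consider the linear forms
$$ \alpha_i\,=\,y-\sum_{j=1}^{i}T^{-m_j}u_j \qquad{\rm and}\qquad \beta_i\,=\,y+\sum_{j=1}^{i}u_j \qquad \hbox{for } i=0,1,\ldots,r.$$
Our cost function is $\beta=\beta_r$, and our polytope is
\begin{equation}
\label{eq:cube}
Q\,=\,\bigl\{\,w\in\RR^N_{\geq0}\,:\,\alpha_r=1 \,\hbox{ and }\, u_i+v_i=T^{m_i}\alpha_{i-1}-\beta_{i-1}\,\hbox{ for } i=1,\ldots,r\,\bigr\}.
\end{equation}
This adapts the description of regular polygons by iterated reflections \cite{BN,KP}, with the circle replaced by a hyperbola. Note that $u_1+v_1=(T-1)y$ on $Q$.

\begin{lemma} \label{lem:cube}
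The polytope $Q$ is the convex hull of points $w_0,\ldots,w_{2^r-1}$ such that:
\begin{enumerate}
\item[(a)] $y(w_k)=T^k$ and $\beta(w_k)=T^{2k}$.
\item[(b)] $u_1(w_k)=0$ if $k\equiv0,3 \pmod 4$, and $v_1(w_k)=0$ if $k\equiv1,2\pmod 4$.
\item[(c)] As a function of $T$, each coordinate of $w_k$ is $0$ or $T^a$ or $T^a-T^{a'}$, for fixed integers $a>a'$. No coordinate vanishes at all of the points $w_k$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal K_i$ be the cone of nonnegative vectors $(y,u_1,v_1,\ldots,u_i,v_i)$ that satisfy the equations for $u_1+v_1,\ldots,u_i+v_i$. We claim that $\mathcal K_i$ is generated by $2^i$ vectors, indexed by $0\leq k<2^i$, on which $(\alpha_i,y,\beta_i)=(T^{-k},1,T^k)$. This is clear for $i=0$. On the $k$th generator of $\mathcal K_{i-1}$, the form $T^{m_i}\alpha_{i-1}-\beta_{i-1}$ takes the value $T^{m_i-k}-T^k$. This is positive since $k<2^{i-1}$. Hence $\mathcal K_i$ is generated by two lifts of each old generator. The lift with $u_i=0$ has index $k$. The lift with $v_i=0$ has $(\alpha_i,\beta_i)=(T^{k-m_i},T^{m_i-k})$, so it has index $m_i-k$. The claim follows.

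Let $w_k$ be $T^k$ times the $k$th generator of $\mathcal K_r$. Then $Q$ is the convex hull of the $w_k$, and (a) and (c) hold. Property (b) holds for $\mathcal K_1$. It persists for $i\geq2$ because $m_i-k\equiv3-k \pmod 4$.
\end{proof}

\begin{example}[$r=2$]
Here $Q$ is a quadrilateral in $\RR^5$. Its vertices are
$$ \begin{array}{ll}
w_0=(1,\,0,\,T-1,\,0,\,T^3-1), & w_1=T\cdot(1,\,T-1,\,0,\,0,\,T^2-T),\\
w_2=T^2\cdot(1,\,T-1,\,0,\,T^2-T,\,0), & w_3=T^3\cdot(1,\,0,\,T-1,\,T^3-1,\,0).
\end{array} $$
The shadow of $Q$ in the $(y,\beta)$-plane is inscribed in the parabola $\beta=y^2$.
\hfill $\diamond$ \end{example}

For $1\leq k<2^r$ we set $Q_k=\{w\in Q:\beta(w)\leq T^{2k}\}$. For a vector $\Delta$ we abbreviate $T^\Delta=(T^{\Delta_1},\ldots,T^{\Delta_N})$. The vector $\Delta^{(k)}$ below is the tropical barycenter of $Q_k$, in the sense of \cite{ABGJ}.

\begin{lemma} \label{lem:box}
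Let $C=2^{r+2}$. There is a vector $\Delta^{(k)}\in\ZZ^N$, independent of $T$ and with $y$-coordinate $k$, such that every $w\in Q_k$ satisfies $w\leq C\,T^{\Delta^{(k)}}$, and some $\bar w_k\in Q_k$ satisfies $\bar w_k\geq C^{-1}T^{\Delta^{(k)}}$.
\end{lemma}

\begin{proof}
Put $\omega_i=\min(1,T^{2k-2i})$ and $\hat w=\sum_i\omega_iw_i$. A convex combination $w=\sum_i\lambda_iw_i$ in $Q_k$ has $\lambda_i\leq\omega_i$, so $w\leq\hat w$. The point $\bar w_k=2^{-r-1}\hat w+(1-2^{-r-1}\sum_i\omega_i)\,w_0$ of $Q$ has cost at most $T^{2k}/2+1$, so it lies in $Q_k$. By Lemma \ref{lem:cube}(c), each coordinate of $\hat w$ is a nonempty sum of at most $2^r$ terms, each in an interval $[T^a/2,T^a]$ with $a$ independent of $T$. Let $\Delta^{(k)}$ record the largest such $a$ in each coordinate. Then $\frac12T^{\Delta^{(k)}}\leq\hat w\leq2^rT^{\Delta^{(k)}}$. For the coordinate $y$, the exponents are $\min(i,2k-i)$, and their maximum is $k$.
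\end{proof}

The next lemma says that a rough lower bound on $y$ suffices to force zigzags. Set $z=(u_1-v_1)/(T-1)$.

\begin{lemma} \label{lem:sign}
Let $R\geq1$ and $\eta T\geq8R$. Suppose that $w\in Q_k$ has $y(w)\geq\eta T^k$. If $k\equiv1\pmod4$ then $u_1>Rv_1$ and $z\geq1$ at $w$. If $k\equiv3\pmod4$ then $v_1>Ru_1$ and $z\leq-1$ at $w$.
\end{lemma}

\begin{proof}
Write $w=\sum_i\lambda_iw_i$ as a convex combination. We have $\sum_{i<k}\lambda_iT^i\leq T^{k-1}$ and $\sum_{i>k}\lambda_iT^i\leq T^{-k-1}\beta(w)\leq T^{k-1}$. If $k\equiv1$ then $v_1(w_k)=0$, and hence
$$ v_1(w)\,\leq\,2(T-1)T^{k-1}\,\leq\,(T-1)\,y(w)/(4R). $$
Since $u_1+v_1=(T-1)y$, this gives $u_1>Rv_1$ and $z\geq y/2\geq1$. The other case is symmetric.
\end{proof}

\section{Arbitrary Regularizers}
\label{sec3}

\begin{theorem} \label{thm:main}
Let $r\geq4$, $n\geq2r+3$ and $R\geq1$. For every regularizer $\Phi$ on $\RR^n_{\geq0}$ there is a linear program (\ref{eq:LP}) with integer data whose $\Phi$-path has total curvature at least $2^r$ and has $2^{r-1}-1$ zigzags of amplitude $R$.
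\end{theorem}

By Proposition \ref{prop:steps}, no choice of regularizers, one for each $n$, yields a path-following method of that kind whose number of steps is bounded by a polynomial in $n$. This remains true if the width of the neighborhood is an arbitrary function of $n$.

After setting surplus variables equal to $1$, we may assume $\RR^n=\RR^2\times\RR^N$. Let $\star$ denote the coordinatewise product. By an {\em embedding} of $Q$ we mean a rational affine map
$$ \iota:\RR^N\to\RR^2\times\RR^N,\quad w\,\mapsto\,\bigl(a(w),\,\sigma\star\pi(w)\bigr), $$
where $\pi$ permutes the coordinates, $\sigma$ is a positive vector, and $a$ is positive on $Q$. The image $\iota(Q)$ is the intersection of $\RR^n_{\geq0}$ with a rational affine space, and it contains a positive vector. It is therefore a polytope $P_{A,b}$. We say that an affine map $\iota$ is {\em thin} if some fixed vector makes an angle less than $0.05$ with $\iota(w')-\iota(w)$, for all $w,w'\in Q$ with $z(w')-z(w)\geq1$. By compactness, this is an open condition on $\iota$.

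\begin{proposition} \label{prop:key}
There exist an integer $T\geq 2$, a number $\eta\geq8R/T$ and a thin embedding $\iota$ of $Q$ such that, for all $1\leq k<2^r$, the minimizer of $\,\Phi\circ\iota$ on $Q_k$ satisfies $y\geq\eta T^k$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take the polytope $\iota(Q)$ with the cost induced by $\beta$, and clear denominators. By Lemma \ref{lem:level}, the minimizers for $k=1,3,5,\ldots,2^r-1$ give $2^{r-1}$ successive points on the $\Phi$-path. By Lemma~\ref{lem:sign}, they form $2^{r-1}-1$ zigzags in the two coordinates that are multiples of $u_1$ and $v_1$. Moreover, $z$ is alternately $\geq1$ and $\leq-1$ at these points. Since $\iota$ is thin, each turning angle of the inscribed polygonal line exceeds $\pi-0.1>3$. Finally, $3(2^{r-1}-2)\geq2^r$.
\end{proof}

It remains to prove Proposition \ref{prop:key}. There are two cases, according to the values of $\Phi$ on the face $\RR^2_{>0}\times\{0\}$.

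\subsection{The Finite Case}

Suppose that $\phi(p)=\Phi(p,0)$ is finite for all $p\in\QQ^2_{>0}$. This holds for the entropy. Then $\phi$ is finite, strictly convex and continuous on $\RR^2_{>0}$. It is differentiable almost everywhere, and its gradient vanishes at most once. Fix a point $p$ at which $\nabla\phi(p)$ exists and is nonzero. Take $\eta=1/2$ and $T\geq16R$. Choose $e,e'\in\RR^2$ with $\nabla\phi(p)\cdot e=-1$ and $\nabla\phi(p)\cdot e'=0$, and put
$$ a(w)\,=\,p+\delta\bigl(y(w)\,e+z(w)\,e'\bigr). $$
We take $e'$ so long that $w\mapsto(a(w),0)$ is thin. This does not depend on $\delta>0$.

As $\delta\to0$ we have $\phi(a(w))=\phi(p)-\delta y(w)+o(\delta)$, uniformly on $Q$. Consider the positive point $w_k'=\frac34w_k+\frac14\bar w_k$ in $Q_k$ and the compact set $Z_k=\{w\in Q_k:y(w)\leq T^k/2\}$. For small $\delta$, the map $a$ is positive on $Q$, and
\begin{equation}
\label{eq:strict}
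\phi(a(w_k'))\,<\,\min_{w\in Z_k}\phi(a(w))\qquad\hbox{for all } k.
\end{equation}
Fix such a $\delta$, and perturb $a$ to a rational map with the same properties. Now set $\iota(w)=(a(w),\delta'w)$, where $\delta'>0$ is rational and tends to $0$. By convexity, $\limsup\Phi(\iota(w'_k))$ is at most the left side of (\ref{eq:strict}). By lower semicontinuity, $\liminf\min_{Z_k}\Phi\circ\iota$ is at least the right side. Hence, for small $\delta'$, the embedding $\iota$ is thin and the minimizer on $Q_k$ lies outside $Z_k$. This proves Proposition \ref{prop:key} in the finite case. \qed

\subsection{The Barrier Case}

Suppose now that $\Phi(p,0)=\infty$ for some $p\in\QQ^2_{>0}$. We zoom in at this point by setting $\Phi_\delta(a,w)=\Phi(p+\delta a,\delta w)$. For small $\delta$, a definite increase in all coordinates of $w$ lowers $\Phi_\delta$, whatever happens to $a$.

\begin{lemma} \label{lem:monotone}
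Given $M\geq1$, the following holds for all small $\delta>0$. If all entries of $a,a',w,w'$ are at most $M$ in absolute value, $w\geq0$, and $w'-w\geq\frac1M\one$, then $\Phi_\delta(a',w')<\Phi_\delta(a,w)$.
\end{lemma}

\begin{proof}
Let $\delta<\delta_0=\min(p_1,p_2)/(6M)$. Put $x=(p+\delta a,\delta w)$ and $x''=x+\delta_0(a'-a,w'-w)$. The point $x''$ lies in a compact subset of $\RR^n_{>0}$ that depends only on $p$ and $M$. The function $\Phi$ is bounded on that set. Since $\Phi$ is lower semicontinuous at $(p,0)$, we have $\Phi(x)>\Phi(x'')$ once $\delta$ is small enough in terms of $\Phi,p,M$. The positive point $x'=(p+\delta a',\delta w')$ lies strictly between $x$ and $x''$. Hence $\Phi(x')<\Phi(x)$.
\end{proof}

Our other tool is Gallai's theorem \cite[Chapter 2]{GRS}, the multidimensional version of van der Waerden's theorem. We use its finite form. {\em For every finite set $S\subset\ZZ^N$ and every number of colors, there is a finite set $\mathcal G\subset\ZZ^N$ such that each coloring of $\mathcal G$ has a monochromatic subset $v+\lambda S$, where $v\in\ZZ^N$ and $\lambda$ is a positive integer.} Here $\ZZ^N$ will be a lattice of logarithms. Translating by $v$ then means scaling the coordinates of $Q$, and dilating by $\lambda$ means raising $T$ to a power. The order of the choices below is important.

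\smallskip\noindent{\em Constants.} With $C$ from Lemma \ref{lem:box}, put $K=4C^2$ and $\eta=CK^{-N}$. Fix an integer $T_0\geq8R/\eta$. For $j=1,\ldots,N$, fix a permutation $\pi_j$ that moves the coordinate $y$ to position $j$. Let $S$ be the set of all vectors $\pi_j(\Delta^{(k)})$, and let $\mathcal G$ be given by Gallai's theorem for $S$ and $N$ colors. For $j=0,\ldots,N$, let $e^{(j)}\in\RR^N$ have its first $j$ entries equal to $K^{j-N}$ and its other entries equal to $K^j$. Passing from $e^{(j-1)}$ to $e^{(j)}$ multiplies the $j$th entry by $K^{1-N}$ and all other entries by $K$. These vectors form a cycle, as $e^{(0)}=e^{(N)}=\one$.

\smallskip\noindent{\em Candidates.} There are finitely many triples $(v,\lambda,j)$ with $v+\lambda S\subseteq\mathcal G$ and $1\leq j\leq N$. To each of them we attach the polytope $Q$ with parameter $T=T_0^\lambda$ and the map
\begin{equation}
\label{eq:iota}
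\iota(w)=(p,0)+\delta\,\bigl((\Lambda z(w),0),\ \sigma\star\pi_j(w)\bigr),\qquad\hbox{where }\ \sigma=2C\,e^{(j-1)}\star T_0^{\,v}.
\end{equation}
Fix an integer $\Lambda$ so large that all these maps are thin. This does not depend on $\delta$. Next fix $M$ so large that, for all candidates, $|\Lambda z(w)|$ and the entries of $\sigma\star\pi_j(w)$ are at most $M$ on $Q$. We also require that all entries of $e^{(i)}\star T_0^{\,g}$ lie in $[2/M,M]$, for all $i$ and all $g\in\mathcal G$. Finally, fix a rational $\delta<\min(p_1,p_2)/M$ as in Lemma \ref{lem:monotone}. Every candidate (\ref{eq:iota}) is now a thin embedding.

\smallskip\noindent{\em Coloring.} For $g\in\mathcal G$, consider the real numbers $f_i(g)=\Phi_\delta(0,e^{(i)}\star T_0^{\,g})$. Since $f_0(g)=f_N(g)$, there is an index $j\geq 1$ with $f_{j-1}(g)\leq f_j(g)$. We color $g$ by such an index. Gallai's theorem gives a set $v+\lambda S\subseteq\mathcal G$ whose points all have the same color $j$. We claim that the candidate $(v,\lambda,j)$ satisfies Proposition \ref{prop:key}. Note that $\eta T\geq\eta T_0\geq8R$.

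\smallskip\noindent{\em Verification.} Fix $k$. Put $g=v+\lambda\pi_j(\Delta^{(k)})$, and let $\xi=e^{(j-1)}\star T_0^{\,g}$ and $\xi'=e^{(j)}\star T_0^{\,g}$. Then $\sigma\star\pi_j(T^{\Delta^{(k)}})=2C\xi$. Lemma \ref{lem:box} gives $\sigma\star\pi_j(\bar w_k)\geq2\xi$. Suppose that $w\in Q_k$ has $y(w)<\eta T^k$. By the same lemma, $\sigma\star\pi_j(w)\leq2C^2\xi=\frac12K\xi$. Moreover, the $j$th entry of $\sigma\star\pi_j(w)$ is less than $2C\eta\,\xi_j=\frac12K^{1-N}\xi_j$. Hence $\sigma\star\pi_j(w)\leq\frac12\xi'$. We apply Lemma \ref{lem:monotone} twice, and we use that $g$ has color $j$:
$$ \Phi(\iota(\bar w_k))\,<\,\Phi_\delta(0,\xi)\,\leq\,\Phi_\delta(0,\xi')\,<\,\Phi(\iota(w)). $$
So $w$ is not the minimizer on $Q_k$. This completes the proof of Proposition \ref{prop:key}. \qed

\section{Optimal Transport}
\label{sec4}

In a transportation problem, $P_{A,b}$ is the set of nonnegative matrices with prescribed positive row and column sums. The matrix $A$ is now fixed, so we can no longer scale its columns. Instead, we make one row sum and one column sum very large.

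\begin{theorem} \label{thm:OT}
Let $\sum_iH(x_i)$ be a regularizer with $H(t)/t\to\infty$ as $t\to\infty$, for instance $H=H_q$ with $q\geq1$. For all $r\geq4$ and $R\geq1$ there is a transportation problem of format $(4r+2)\times(2r+2)$, with integer data, whose $H$-path has total curvature at least $2^{r-1}/\sqrt r$ and has $2^r-1$ zigzags of amplitude $R$.
\end{theorem}

We use the counting network of Disser and Skutella \cite{DS}, which goes back to Zadeh \cite{Zad}. The network $\mathcal N_0$ is a single arc $s_0\to t_0$ of capacity $1$ and cost $0$. We obtain $\mathcal N_i$ from $\mathcal N_{i-1}$ by adding two nodes $s_i,t_i$ and four arcs of capacity $2^{i-1}$. The {\em straight} arcs $s_i\to s_{i-1}$ and $t_{i-1}\to t_i$ have cost $0$. The {\em crossing} arcs $s_i\to t_{i-1}$ and $s_{i-1}\to t_i$ have cost $2^i-1$. We include a proof of the known properties that we need.

\begin{lemma} \label{lem:network}
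The values of integral flows from $s_i$ to $t_i$ in $\mathcal N_i$ are $k=0,1,\ldots,2^i$. For each $k$ there is a unique cheapest integral flow. It has cost $k^2-k$, and it sends $k \bmod 2$ units along $s_0\to t_0$. The cheapest flows for $k$ and $k+1$ differ by at most $1$ on each arc.
\end{lemma}

\begin{proof}
We use induction on $i$. Suppose a flow of value $k$ sends $l$ units through $\mathcal N_{i-1}$. The two crossing arcs carry $k-l$ units in total, and the two straight arcs carry $k+l$. Hence $0\leq l\leq\min(k,2^i-k)$. The cost is at least $l^2-l+(2^i-1)(k-l)$, which is strictly decreasing in the integer $l\leq2^{i-1}$. The largest $l$ is attained in a unique way. If $k\leq2^{i-1}$ then $l=k$ and the crossing arcs are empty. Otherwise $l=2^i-k$, the straight arcs are full, and each crossing arc carries $k-2^{i-1}$. In both cases the cost is $k^2-k$ and $l\equiv k\pmod2$. The last assertion also follows from these formulas.
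\end{proof}

Add a return arc $t_r\to s_r$ of cost $1$ and integer capacity $M\geq2^{r+2}$ to $\mathcal N_r$. We encode circulations by matrices in the standard way. The rows are the $4r+2$ arcs, and the sum of a row is the capacity of that arc. The columns are the $2r+2$ nodes, and the sum of a column is the total capacity leaving that node. The cell $(e,{\rm head}(e))$ has the cost of the arc $e$, and the cell $(e,{\rm tail}(e))$ has cost $0$. All other cells are called {\em forbidden}, and they have cost $4^{r+2}$. Feasible matrices that avoid the forbidden cells correspond to circulations, where $x_{e,{\rm head}(e)}$ is the flow on $e$.

The row of the return arc and the column $t_r$ both have sum $M$. We write their common entry as $M-\kappa$. Thus $\kappa$ is the sum of the other entries in that row. The remaining rows add up to less than $2^{r+2}$, and so do the remaining columns. Hence $0\leq\kappa<2^{r+2}$. Deleting the entry $M-\kappa$ identifies our transportation polytope with a lattice polytope $\mathcal P$ that does not depend on $M$. Its $\ell_1$-diameter is less than $2^{r+4}$. Let $\mathcal P_0\subset\RR^{8r+3}$ be the face of $\mathcal P$ on which the forbidden cells vanish, with those coordinates removed. The cheapest flows in Lemma~\ref{lem:network} give points $F_0,\ldots,F_{2^r}$ of both polytopes, with $\kappa(F_k)=k$ and $c\cdot F_k=k^2$. Each coordinate of $\mathcal P_0$ is positive at $F_0$ or at some $F_{2^i}$.

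\begin{lemma} \label{lem:force}
Let $P$ be $\mathcal P$ or $\mathcal P_0$, let $\Psi(x)=\sum_iH(x_i)$ be a regularizer, and let $0<\gamma<1$. There is a number $S>0$ with the following property. Let $h$ be a function on $[0,2^{r+2}]$ whose difference quotients are at most $-S$, and let $g:P\to[0,2]$. Then, for $1\leq k\leq2^r$, every minimizer of $\,\Psi(x)+h(\kappa(x))+g(x)$ on $\{x\in P:c\cdot x\leq k^2\}$ satisfies $\|x-F_k\|_1\leq\gamma$. For $H=H_q$ we can take $\log S=O_q(r+\log(1/\gamma))$.
\end{lemma}

\begin{proof}
The function $c\cdot x-2k\,\kappa(x)+k^2$ vanishes at $F_k$, and it is at least $1$ at every other lattice point of $P$. For circulations this follows from Lemma \ref{lem:network}. For the other points it holds because $4^{r+2}>2k\kappa$. Suppose $c\cdot x\leq k^2$, and write $x$ as a convex combination of lattice points of $P$. The points other than $F_k$ have total weight at most $2k(k-\kappa(x))$. Therefore
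\begin{equation}
\label{eq:stable}
\|x-F_k\|_1\,\leq\,2^{2r+5}\,(k-\kappa(x)).
\end{equation}

For each coordinate, pick a vertex of $P$ at which it is positive. Average these vertices, and mix the result with $F_0$. This gives a point $x^\circ\in P$ of cost at most $1$ whose entries are all at least $2^{-O(r)}$. Put $\delta=2^{-3r-6}\gamma$ and $x_k'=(1-\delta)F_k+\delta x^\circ$. This point has cost at most $k^2$, and $\kappa(x'_k)\geq k-2^r\delta$. Take
$$ S\,=\,\delta^{-1}\bigl(2+\max\nolimits_k\Psi(x_k')-\min\nolimits_P\Psi\bigr). $$
Comparing a minimizer $x$ with $x'_k$ gives $\kappa(x)\geq\kappa(x_k')-\delta\geq k-2^{r+1}\delta$. Now apply (\ref{eq:stable}). The bound for $H_q$ holds because the entries of $x_k'$ are at least $2^{-O(r)}\gamma$, and all entries on $P$ are at most $2^{r+2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:OT}]
Apply Lemma \ref{lem:force} to $\mathcal P$ with $\gamma=1/(100R)$, $g=0$ and $h(\kappa)=H(M-\kappa)$. Since $H$ is convex and superlinear, the hypothesis on $h$ holds for large $M$. By Lemma \ref{lem:level}, the $H$-path passes successively within $\ell_1$-distance $2\gamma$ of the full matrices given by $F_1,\ldots,F_{2^r}$. In these matrices, the two allowed cells of the row $s_0\to t_0$ alternate between $(1,0)$ and $(0,1)$. This gives the zigzags.

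Consecutive matrices differ in at most $8r+4$ entries, each by $\pm1$. So the edges of our inscribed polygonal line have length at most $\sqrt{8r+4}+0.04\leq3.02\sqrt r$. One coordinate of these edges is alternately $\geq0.98$ and $\leq-0.98$. Hence each of the $2^r-2$ turning angles is at least $1.96/(3.02\sqrt r)$. Their sum is at least $2^{r-1}/\sqrt r$.
\end{proof}

\begin{remark}
The example can be given in the form used in data science. Dividing the margins by their total mass only rescales the entropic path. Adding constants to rows or columns of $c$ does not change the path. Up to such constants, $c_{ij}$ is the squared Euclidean distance between the $j$th unit vector and $-\frac12$ times the $i$th row of $c$.
\end{remark}

For the entropy, our number $M$ is doubly exponential in $r$. We can avoid such numbers by leaving the class of transportation problems.

\begin{theorem} \label{thm:bits}
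Let $q\neq0$, $r\geq4$ and $R\geq1$. There is a linear program (\ref{eq:LP}) with $n\leq8r+6$, whose entries are integers with $O_q(r+\log R)$ bits, and whose $H_q$-path has total curvature at least $2^{r-1}/\sqrt r$ and has $2^r-1$ zigzags of amplitude $R$.
\end{theorem}

\begin{proof}
We append coordinates to $\mathcal P_0$, and we use Lemma \ref{lem:force} with $\gamma=1/(100R)$. For $q>1$ we append $M-\kappa$ and argue as above. Since $H_q'(t)=t^{q-1}/(q-1)$, we can take $\log M=O_q(r+\log R)$.

Now let $q\leq1$. Write $f\in[0,1]$ for the flow on $s_0\to t_0$. For an integer $\Lambda\geq20\sqrt r$, we append the three coordinates $\Lambda^2+\Lambda f$, $\ \Lambda^2-\Lambda f$ and
$$ x_0\,=\,\begin{cases}\Lambda\,(2^{r+3}-\kappa)&\hbox{if } q=1,\\ \Lambda\,(1+\kappa)&\hbox{if } 0<q<1,\\ (1+\kappa)/\Lambda&\hbox{if } q<0.\end{cases} $$
Up to a constant, the first two contribute $g=H_q(\Lambda^2+\Lambda f)+H_q(\Lambda^2-\Lambda f)-2H_q(\Lambda^2)$. We have $0\leq g\leq\Lambda^2(\Lambda^2-\Lambda)^{q-2}\leq2$. The derivative of $h(\kappa)=H_q(x_0)$ is at most $-\Lambda$ if $q=1$. It equals $-\Lambda^{|q|}(1+\kappa)^{q-1}/(1-q)$ otherwise. Hence Lemma \ref{lem:force} applies for some $\Lambda$ with $\log\Lambda=O_q(r+\log R)$. The zigzags follow as before. The edges of the inscribed polygonal line now have length at most $2\Lambda$, and one of their coordinates is alternately $\geq0.98\Lambda$ and $\leq-0.98\Lambda$. So each of the $2^r-2$ turning angles is at least $0.98$.
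\end{proof}

\section{Unimodular Matrices}
\label{sec5}

A matrix is {\em totally unimodular} if all its minors are $0$ or $\pm1$. The matrices of transportation problems have this property. The next result shows that the range $q\geq1$ in Theorem \ref{thm:OT} is sharp.

\begin{theorem} \label{thm:TU}
Fix $q<1$, and let $A$ be totally unimodular. For all $b$ and $c$, the $H_q$-path of (\ref{eq:LP}) has total curvature $O_q(n^4\log n)$, and it has $O_q(n^3\log n)$ zigzags of amplitude $2$.
\end{theorem}

We shall split the path into a few short pieces and a few long pieces on which the variables are well separated in size. This idea is due to Vavasis and Ye \cite{VY}, for $q=0$. The additional task is to control the unit tangent vector on the long pieces, where it can still turn.

Let $L_A$ be the row space of $A$. We assume $c\notin L_A$, since otherwise the path is a point. Put $\theta=1-q>0$ and $\epsilon=\theta e^{-\theta t}$, where $t\in\RR$. The derivative $H_q'$ tends to $-\infty$ at $0$, so the path $x=x(t)$ is positive and smooth. The Lagrange conditions say that
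\begin{equation}
\label{eq:lagrange}
s\in c+L_A,\qquad\hbox{where }\ s_j=(e^{-t}/x_j)^\theta.
\end{equation}
Let $D={\rm diag}(x_j/s_j)$, $\ \Sigma=DA^\top(ADA^\top)^{-1}A$ and $\Pi=I-\Sigma$. Then $\Pi$ is the projection onto $\ker A$ along $DL_A$. Define $\xi_j=-\dot x_j/x_j$ and $\Xi={\rm diag}(\xi)$. Differentiating (\ref{eq:lagrange}) gives $x=-\dot x-\theta^{-1}D\dot s$, where $\dot x\in\ker A$ and $\dot s\in L_A$. Hence
\begin{equation}
\label{eq:xdot}
\dot x\,=\,-\Pi x\,=\,-\Pi Dc\,\neq\,0.
\end{equation}
Whenever $D$ varies with derivative $YD$, for a diagonal matrix $Y$, the derivative of $\Sigma$ is $\Pi Y\Sigma$. Along our path, $Y=\theta I-\lambda\Xi$ with $\lambda=1+\theta$. For the tangent vector $v=e^{-\theta t}\dot x$ we obtain
\begin{equation}
\label{eq:ode}
\dot\Pi=\lambda\,\Pi\,\Xi\,\Sigma\qquad{\rm and}\qquad\dot v=-\lambda\,\Pi\,\Xi\,v.
\end{equation}
The total curvature is the integral over $t \in \RR$ of the {\em turning rate} ${\rm dist}(\dot v,\RR v)/\|v\|$.

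We use two standard consequences of total unimodularity. First, every vector in $\ker A$ or in $L_A$ is a positive combination of at most $n$ vectors with entries $0,\pm1$ that lie in the same space and agree with it in sign \cite{ENV}. Second, for a column basis $B$ of $A$, let $\Sigma_B$ be the projection onto $\RR^B$ along $\ker A$. Its entries are $0,\pm1$, and its diagonal is the indicator vector of $B$. The Cauchy--Binet formula gives
\begin{equation}
\label{eq:CB}
\Sigma\,=\,\mathbb E\,[\Sigma_B],\qquad\hbox{where }\ {\rm Prob}(B)\ \hbox{ is proportional to }\ \textstyle\prod_{i\in B}D_{ii};
\end{equation}
see \cite{BT}. Hence all entries of $\Sigma$ and $\Pi$ lie in $[-1,1]$, and both matrices have operator norm at most $n$. Since $\Pi D$ is symmetric, we also have $|\Pi_{ji}|\leq D_{jj}/D_{ii}$. Define $\widetilde\Pi_{ji}=\Pi_{ji}x_i/x_j$ and $\theta_0=\min(1,\theta)$. Then
\begin{equation}
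\label{eq:decay}
|\widetilde\Pi_{ji}|\,\leq\,\min\bigl(x_i/x_j,\,(x_j/x_i)^\theta\bigr)\,\leq\,\exp\bigl(-\theta_0|\log(x_i/x_j)|\bigr).
\end{equation}
By (\ref{eq:xdot}) we have $\xi=\widetilde\Pi\,\one$, and so $\|\xi\|_\infty\leq n$.

Fix a strictly complementary optimal pair for (\ref{eq:LP}). This consists of $\bar x\in P_{A,b}$ and a nonnegative $\bar s\in c+L_A$ such that, for each $i$, exactly one of $\bar x_i,\bar s_i$ is positive. We attach a {\em level} $\ell_i(t)$ to each index. If $\bar x_i>0$ then this is the {\em constant level} $\ell_i=\bar x_i$. If $\bar s_i>0$ then it is the {\em falling level} $\ell_i=e^{-t}\bar s_i^{-1/\theta}$, so that $\bar s_i/s_j=(x_j/\ell_i)^\theta$. Both kinds occur, since $b\neq0$ and $c\notin L_A$.

\begin{lemma} \label{lem:levels}
Let $\Gamma=(2n)^{1+1/\theta}$. For all $t$ we have $\bar x\leq\Gamma x$ and $\bar s\leq\Gamma^\theta s$. Moreover, each coordinate $x_j$ is within a factor $\Gamma^2$ of some level $\ell_i$.
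\end{lemma}

\begin{proof}
Put $z=x-\bar x\in\ker A$ and $z'=s-\bar s\in L_A$, and suppose $z_jz_j'\neq0$. The sign-compatible decompositions yield vectors $g\in\ker A$ and $g'\in L_A$ with entries $0,\pm1$ and $g_jg_j'\neq0$, such that $g_iz_i\geq|z_j|/n$ on the support of $g$, and $g'_iz'_i\geq|z'_j|/n$ on the support of $g'$. Since $g\cdot g'=0$, the products $g_ig_i'$ take both signs. By complementarity, $z_i$ and $z_i'$ are never both negative. So, among the indices $i$ with
\begin{equation}
\label{eq:pair}
|z_i|\geq|z_j|/n\qquad{\rm and}\qquad|z_i'|\geq|z_j'|/n,
\end{equation}
there is one with $z_i,z_i'>0$ and there is one with $z_iz_i'<0$.

Suppose $\bar x_j>2x_j$. An index of the first kind has $x_i\geq\bar x_j/(2n)$ and $s_i\geq s_j/n$. The latter means $x_i\leq n^{1/\theta}x_j$. Hence $\bar x_j\leq\Gamma x_j$. Similarly, if $\bar s_j>2s_j$ then we find $i$ with $s_i\geq\bar s_j/(2n)$ and $x_i\geq x_j/n$. This gives $\bar s_j\leq2n^{1+\theta}s_j\leq\Gamma^\theta s_j$.

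For the last assertion, the level $\ell_j$ works if $|z_j|<x_j/2$ or $|z'_j|<s_j/2$. Otherwise we take an index $i$ of the second kind in (\ref{eq:pair}). If $z_i<0<z_i'$ then $\ell_i=\bar x_i\geq x_j/(2n)$ and $s_i\geq s_j/(2n)$. Hence $\ell_i\leq\Gamma x_i\leq\Gamma(2n)^{1/\theta}x_j$. If $z_i'<0<z_i$ then $\bar s_i\geq s_j/(2n)$ and $x_i\geq x_j/(2n)$. Hence $\ell_i\leq(2n)^{1/\theta}x_j$ and $\ell_i\geq x_i/\Gamma\geq x_j/(2n\Gamma)$.
\end{proof}

There are at most $n^2$ times at which a falling level meets a constant level. Let $\delta(t)$ be the distance from $t$ to this set of times. At time $t$, any two levels of different kinds differ by a factor of at least $e^{\delta(t)}$. Put $G=2\log\Gamma$, and consider an interval on which $\delta>2G$. There each $x_j$ is within a factor $\Gamma^2$ of levels of exactly one kind. By continuity, that kind does not change. We call $j$ {\em steady} or {\em falling} accordingly. Let $X$ be the diagonal matrix with $X_{jj}=0$ for steady $j$ and $X_{jj}=1$ for falling $j$.

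\begin{lemma} \label{lem:separate}
On such an interval, write $\zeta=e^{-\theta_0(\delta-2G)}$. Then $\|\Xi-X\|\leq n\Gamma^{1+\theta}\zeta$ and $\|\Pi X\Sigma\|\leq n^2\zeta$.
\end{lemma}

\begin{proof}
If exactly one of $i,j$ is steady then $|\log(x_i/x_j)|\geq\delta-2G$, and so $|\widetilde\Pi_{ji}|\leq\zeta$ by (\ref{eq:decay}). The identities $\Pi x=\Pi D\bar s$ and $\Sigma x=\Sigma\bar x$ can be written as
\begin{equation}
\label{eq:xi}
\xi_j=\sum_i\widetilde\Pi_{ji}\,\frac{\bar s_i}{s_i}\qquad{\rm and}\qquad1-\xi_j=\sum_i(I-\widetilde\Pi)_{ji}\,\frac{\bar x_i}{x_i}.
\end{equation}
Suppose $i$ is steady and $\bar s_i>0$. Then $|\log(x_i/\ell_i)|\geq\delta-G>G$, while $x_i/\ell_i\leq\Gamma$ by Lemma \ref{lem:levels}. Hence $x_i/\ell_i\leq e^{G-\delta}$, and $\bar s_i/s_i\leq\zeta$. In the same way, $\bar x_i/x_i\leq\zeta$ for falling $i$. We use the first sum in (\ref{eq:xi}) for steady $j$ and the second sum for falling $j$. Each term has one factor bounded by $\zeta$ and one factor bounded by $\Gamma^{1+\theta}$. This proves the first inequality.

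For the second, let $\nu={\rm tr}(X\Sigma_B)$ be the number of falling indices in the random basis $B$. Replace $D$ by $e^{hX}D$ in (\ref{eq:CB}), and differentiate at $h=0$. This gives $\Pi X\Sigma={\rm Cov}(\nu,\Sigma_B)$. Since ${\rm tr}(\Pi X\Sigma)=0$, we find
$$ {\rm Var}(\nu)\,=\,{\rm tr}(X\Pi X\Sigma)\,=\,-{\rm tr}\bigl((I-X)\Pi X\Sigma\bigr)\,=\sum_{i\ {\rm steady}}\ \sum_{j\ {\rm falling}}\widetilde\Pi_{ij}\widetilde\Pi_{ji}\,\leq\,n^2\zeta^2. $$
By the Cauchy--Schwarz inequality, each entry of $\Pi X\Sigma$ is at most $n\zeta$ in absolute value.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:TU}]
Put $\omega=5\lambda n^3\Gamma^{1+\theta}\zeta$. Choose $G^*>2G$ with $G^*=O_q(\log n)$ such that $\omega\leq\theta_0e^{-\theta_0(\delta-G^*)}$. The set $\{\delta\leq G^*\}$ has length at most $2n^2G^*$. By (\ref{eq:ode}), the turning rate never exceeds $\lambda n^2$. So this set contributes $O_q(n^4\log n)$ to the total curvature.

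The complement consists of at most $n^2+1$ intervals. Fix one of them, say $J$. Then $\int_J\omega\leq2$. We split the tangent vector as $v=U+V$, where $U=\Pi Xv$. Write $E=\Xi-X$. From (\ref{eq:ode}) and the identity $\Pi X\Pi X=\Pi X-\Pi X\Sigma X$ we get
$$ \dot v+\lambda U=-\lambda\,\Pi Ev\qquad{\rm and}\qquad
\dot U+\lambda U=\lambda\bigl(2\,\Pi X\Sigma X+\Pi E\Sigma X-\Pi X\Pi E\bigr)v. $$
By Lemma \ref{lem:separate}, each of the vectors $\dot v+\lambda U$, $\ \dot U+\lambda U$ and $\dot V$ has norm at most $\omega\|v\|$. So $U$ decays while $V$ is nearly constant. The locally Lipschitz function $\varphi=\|V\|/(\|U\|+\|V\|)$ takes values in $[0,1]$, and the bounds just stated imply
$$ \dot\varphi\,\geq\,\lambda\,\varphi(1-\varphi)-\omega\qquad\hbox{almost everywhere.} $$
Hence $\int_J\lambda\varphi(1-\varphi)\leq3$. Modulo $\RR v$ we have $U\equiv-V$. Also, $\|U\|+\|V\|\leq3n\|v\|$. The turning rate is therefore at most
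$$ \lambda\,\frac{\min(\|U\|,\|V\|)}{\|v\|}+\omega\,\,\leq\,\,6n\,\lambda\,\varphi(1-\varphi)+\omega. $$
So $J$ contributes at most $18n+2$. This proves the bound on the total curvature.

Finally, $\log(x_i/x_j)$ has derivative $\xi_j-\xi_i$. Its total variation on $\{\delta\leq G^*\}$ is $O_q(n^3\log n)$. On each interval $J$ it is an affine function plus a function of total variation at most $4$. Zigzags of amplitude $2$ move it alternately up and down by at least $\log4$. Hence only $O(1)$ of them lie inside $J$, and there are $O_q(n^3\log n)$ in total.
\end{proof}

\begin{remark}
The very large numbers in Theorem \ref{thm:OT} have a reason. Consider the entropic path of a transportation problem with total mass $1$, and put $u=\log x$ and $D={\rm diag}(x)$. The argument for (\ref{eq:xdot}) gives $du/d\log\epsilon=-\Pi^\top u$. Since $|\Pi_{ij}|\leq\min(1,x_i/x_j)$, we obtain $|du_j/d\log\epsilon|\leq n(1+|u_j|)$. So exponentially many zigzags of amplitude $2$ require a doubly exponential range, either for $\epsilon$ or for the entries of $x$. We do not know whether the entropic path has polynomial total curvature when the margins are uniform.
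\end{remark}

\end{document}
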